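\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{claim}[thm]{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cM}{\mathscr M}
\newcommand{\cS}{\mathscr S}
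\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cK}{\mathscr K}
\newcommand{\cP}{\mathscr P}
\newcommand{\cU}{\mathscr U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\wk}{\subset_{\mathrm w}}
\newcommand{\nld}{\not\lessdot}

\begin{document}

\title[Prime factorization and discrete linear groups]{Prime factorization for ${\rm II_1}$ factors arising from discrete linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a discrete subgroup of a finite product of general linear groups over local fields of a common characteristic, and assume that its amenable radical is trivial. We prove that every tensor product decomposition of $\rL(\Gamma)$ comes from a direct product decomposition of $\Gamma$. In particular, $\rL(\Gamma)$ has a unique prime factorization. We also prove that the group measure space factors of all Zariski dense discrete subgroups of simple algebraic groups are prime. Neither finite covolume nor property (T) is needed. The proofs carry Zimmer's method of minimal algebraic subgroups from equivalence relations over to von Neumann subalgebras.
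\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Throughout, $\Gamma$ is a countable group, von Neumann subalgebras are unital, and pmp stands for probability measure preserving.

\subsection*{Introduction}

A type ${\rm II_1}$ factor is {\em prime} if it is not the tensor product of two type ${\rm II_1}$ factors. A splitting $\Gamma=\Gamma_1\times\Gamma_2$ of an icc group gives a splitting $\rL(\Gamma)=\rL(\Gamma_1)\ovt\rL(\Gamma_2)$. It is a basic problem to decide for which groups there are no other tensor product decompositions. Amenable groups have to be excluded, by Connes' theorem \cite{Co75}.

Ge proved that free group factors are prime \cite{Ge96}. Ozawa extended this to icc hyperbolic groups and nonamenable icc discrete subgroups of rank one simple Lie groups \cite{Oz03}, and Ozawa--Popa treated products of such groups \cite{OP03}. Drimbe--Hoff--Ioana solved the problem for icc groups that are measure equivalent to a product of nonelementary hyperbolic groups, and they singled out simple groups of higher rank as a notorious open case \cite{DHI16}. Further classes, again with rank one features, appear in \cite{CKP14,CdSS17}.

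In higher rank, Isono--Marrakchi obtained unique prime factorization for compact actions of property (T) lattices \cite{IM19}. A recent preprint of OpenAI \cite{OAI26} classifies the finite index bimodules between the factor of a property (T) lattice and an arbitrary group factor. Both works concern lattices. To our knowledge, the problem has remained open for general discrete linear groups, and already for thin subgroups of $\SL_n(\Z)$.

More is known for orbit equivalence relations. Extending a theorem of Zimmer \cite{Zi81}, Drimbe--Houdayer \cite{DH24} showed that every free ergodic pmp action of a Zariski dense discrete subgroup of a simple algebraic group gives a strongly prime equivalence relation. They attach to a subrelation an algebraic subgroup of minimal dimension. Minimality makes this subgroup canonical, so any commuting subrelation normalizes it. Zariski density then leaves only degenerate cases, which are recognized by Popa's intertwining theory. As they observe, a prime equivalence relation need not have a prime von Neumann algebra, and their argument is carried out on the points of a measure space. We develop a form of it that applies to arbitrary von Neumann subalgebras, and we use it to solve the problem above for discrete linear groups.

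\subsection*{Statement of the main results}

Denote by $\mathfrak D$ the class of groups that are isomorphic to a discrete subgroup of $\GL_{n_1}(k_1)\times\cdots\times\GL_{n_m}(k_m)$, where $k_1,\dots,k_m$ are local fields of a common characteristic. It contains the discrete subgroups of linear algebraic groups over local fields. It also contains every finitely generated subgroup of $\GL_n(F)$, where $F$ is a global field, because such a group lies in an $S$-arithmetic group.

\begin{letterthm}\label{A}
Let $\Gamma\in\mathfrak D$ have trivial amenable radical. Assume that $\rL(\Gamma)=P_1\ovt P_2$, where $P_1,P_2$ are type ${\rm II_1}$ factors.

Then there are a direct product decomposition $\Gamma=\Gamma_1\times\Gamma_2$, a decomposition $\rL(\Gamma)=P_1^t\ovt P_2^{1/t}$ with $t>0$, and a unitary $u\in\rL(\Gamma)$ such that
$$uP_1^tu^*=\rL(\Gamma_1)\quad\text{and}\quad uP_2^{1/t}u^*=\rL(\Gamma_2).$$
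\end{letterthm}

So for nontrivial $\Gamma$ as above, $\rL(\Gamma)$ is prime if and only if $\Gamma$ is not the direct product of two nontrivial groups. The theorem applies, for example, to every finitely generated subgroup of $\GL_n(\overline{\mathbb Q})$ without nontrivial solvable normal subgroups. It yields the following unique prime factorization.

\begin{lettercor}\label{B}
Let $\Gamma\in\mathfrak D$ be a nontrivial group with trivial amenable radical. Up to order, there is a unique decomposition $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ such that each $\rL(\Gamma_l)$ is a prime type ${\rm II_1}$ factor.

If $\rL(\Gamma)\cong P_1\ovt\cdots\ovt P_p$ with type ${\rm II_1}$ factors $P_j$, then there are a partition $\{1,\dots,k\}=T_1\sqcup\cdots\sqcup T_p$ and $t_1,\dots,t_p>0$ with $t_1\cdots t_p=1$ such that $P_j^{t_j}\cong\rL(\prod_{l\in T_j}\Gamma_l)$ for every $j$.
\end{lettercor}

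When the Zariski closure is simple, we can treat arbitrary actions.

\begin{letterthm}\label{C}
Let $\Gamma\in\mathfrak D$ be nonamenable. Assume that $\Gamma$ has a homomorphism with finite kernel and Zariski dense image into a connected simple adjoint algebraic group over an algebraically closed field.

Then $\rL^\infty(X)\rtimes\Gamma$ is prime for every pmp action $\Gamma\curvearrowright X$ for which it is a factor, and in particular for every essentially free ergodic one.
\end{letterthm}

Theorem \ref{C} covers all the groups in \cite[Theorem A]{DH24}, that is, the Zariski dense discrete subgroups of $\bG(k)$, where $k$ is a local field of characteristic zero and $\bG$ is $k$-isotropic and almost $k$-simple. Indeed, such a group is nonamenable by \cite{Ti72}, and its projection to one geometric factor of the adjoint group has finite kernel. We do not prove strong primeness of these factors. Nor do we treat all linear groups: discreteness is needed in Theorem \ref{thm-bound}, and our proof does not apply to $\SL_n(\Z[t])$.

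\subsection*{Comments on the proofs}

There are three ingredients. The first is Proposition \ref{prop-minimal}, an analogue for subalgebras of the minimal pairs of \cite{Zi81} and \cite[Section 3.1]{DH24} (see also \cite{BDL14}). Almost central vectors replace equivariant maps, and Connes' fusion replaces the product of two such maps. Fusion was used to intersect relative amenability statements by Popa--Vaes \cite{PV11}. Products of invariant means were combined with chain conditions in linear groups by Tucker-Drob \cite{TD14}.

The second ingredient, Theorem \ref{thm-bound}, bounds the number of commuting subalgebras of $D\rtimes\Gamma$ that are nonamenable relative to $D$. It descends from Ozawa's solidity theorem \cite{Oz03} and from the boundary pieces of \cite{BC14,BIP18}. Its proof counts gaps between singular values. A count of Cartan gaps also appears, for lattices, in \cite{OAI26}. We use no result from that paper.

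The third ingredient links the first two. Given $M=P_1\ovt P_2$, we compose the comultiplication of \cite{PV09} with the embedding that places $P_1$ and $P_2$ in different tensor legs. Flips of this kind are central to \cite{IM19}, and the position of comultiplied subalgebras relative to $M\ovt P_j$ is central to \cite{DHI16}. The new step is to iterate the composite map. This produces arbitrarily many commuting copies of $P_1$. Unless the decomposition comes from $\Gamma$, Zimmer's method shows that all of them remain nonamenable, which violates the bound.

\section{Preliminaries}

\subsection{Bimodules and Popa's intertwining theory}

Let $(M,\tau)$ be a tracial von Neumann algebra. For $M$-bimodules, we write $\cF\wk\cE$ if $\|X\|_\cF\le\|X\|_\cE$ for all $X\in M\odot M^{\rm op}$. Equivalently, every vector functional of $\cF$ is a pointwise limit of vector functionals of $\cE\otimes\ell^2$. Weak containment is preserved by restriction to subalgebras, tensor products and Connes' fusion, and $M$ is amenable if and only if $\rL^2(M)\wk\rL^2(M)\otimes\rL^2(M)$ (see \cite{AD95}).

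We write $Q\preceq_MP$ if $\rL^2(M)\otimes_P\rL^2(M)=\rL^2\langle M,e_P\rangle$ has a nonzero $Q$-central vector. This is Popa's intertwining relation \cite{Po03}.

\begin{facts}\label{facts-int}
Assume that $M$ has separable predual.
\begin{itemize}
\item[(i)] If $Q\npreceq_MN_l$ for finitely many subalgebras $N_l$, then there are $y_n\in\cU(Q)$ with $\|E_{N_l}(ay_nb)\|_2\to0$ for all $l$ and all $a,b\in M$.
\item[(ii)] If $Q\preceq_MP$, then $P'\cap M\preceq_MQ'\cap M$.
\end{itemize}
Assume now that $M=P_1\ovt P_2$ with type ${\rm II_1}$ factors $P_j$, and set
$$\cH_1=\rL^2(M)\otimes_{P_1}\rL^2(M)=\rL^2(P_1)\otimes(\rL^2(P_2)\otimes\rL^2(P_2)).$$
\begin{itemize}
\item[(iii)] If $Q\preceq_MP_1$ and both $Q$ and $Q'\cap M$ are type ${\rm II_1}$ factors, then $Q\subset uP_1^tu^*$ for some decomposition $M=P_1^t\ovt P_2^{1/t}$ and some $u\in\cU(M)$.
\item[(iv)] If $P_2\subset Q\subset M$, then $Q=(Q\cap P_1)\ovt P_2$.
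\item[(v)] If an $M$-bimodule $\cF$ has a nonzero $P_1$-central vector, then $\cH_1\wk\cF$.
\end{itemize}
\end{facts}

\begin{proof}
For (i), see \cite[Corollary 2.3]{Po03} and \cite[Section 2.2]{DHI16}. Items (ii), (iii) and (iv) are \cite[Lemma 3.5]{Va07}, \cite[Proposition 12]{OP03} and the splitting theorem of \cite{GK96}.

(v) The $P_1$-central vectors form a nonzero $P_2$-bimodule $\mathscr Y$. Since $P_1$ is a factor, $\langle a\eta,\eta'\rangle=\tau(a)\langle\eta,\eta'\rangle$ for $a\in P_1$ and $\eta,\eta'\in\mathscr Y$. So $\cF$ contains $\rL^2(P_1)\otimes\mathscr Y$. Since $P_2$ is a factor, $P_2\odot P_2^{\rm op}$ acts faithfully on $\mathscr Y$, and the resulting norm dominates the minimal one. Thus $\rL^2(P_2)\otimes\rL^2(P_2)\wk\mathscr Y$.
\end{proof}

\subsection{Almost central vectors}

Let $\cM=D\rtimes\Gamma$ be the crossed product by a trace preserving action on a tracial von Neumann algebra. A vector $\xi$ in an $\cM$-bimodule is {\em subtracial} if $\|\xi x\|\le\|x\|_2$ for all $x\in\cM$. Its {\em density} is the element $0\le a_\xi\le1$ of $\cM$ such that $\|\xi x\|^2=\tau(x^*a_\xi x)$.

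The next notion is a local version of the relative amenability of Ozawa--Popa \cite{OP07}.

\begin{defn}
Let $(\cS,\Tr)$ be a semifinite von Neumann algebra containing $\cM$, and let $Q\subset\cM$. We write $Q\lessdot\cS$ if there is a net of normal positive functionals $\varphi_i$ on $\cS$ such that $\varphi_i|_\cM\le\tau$, $\inf_i\varphi_i(1)>0$ and $\|\varphi_i\circ\Ad(u)-\varphi_i\|\to0$ for all $u\in\cU(Q)$.
\end{defn}

Write $\varphi_i=\Tr(\xi_i^2\,\cdot\,)$. By the Powers--St\o rmer inequality, the conditions say that the $\xi_i\in\rL^2(\cS)_+$ are subtracial, have norms bounded below, and satisfy $\|[u,\xi_i]\|\to0$. We call such a net a {\em witness}. Taking convex combinations of the $\varphi_i$, we may and will assume that the densities $a_{\xi_i}$ converge in $\|\cdot\|_2$ to a nonzero element of $Q'\cap\cM$.

A positive subtracial vector also satisfies $\|x\xi\|\le\|x\|_2$. Hence it suffices to check almost invariance on a group of unitaries that generates $Q$.

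\begin{lem}\label{lem-crit}
Assume that there is $\delta>0$ with the following property. For all $u_1,\dots,u_k\in\cU(Q)$, there are a bimodule $\cF\wk\rL^2(\cS)$, a subtracial vector $\xi\in\cF$ and contractions $w_1,\dots,w_k\in\cM$ with $\|\frac1k\sum_iw_i\xi u_i\|\ge\delta$. Then $Q\lessdot\cS$.
\end{lem}

\begin{proof}
Fix $u_i,\xi,w_i$ as above, and approximate the vector functional of $\xi$ by those of vectors $\xi_n\in\rL^2(\cS)\otimes\ell^2$. The densities $a_n\in\rL^1(\cM)$ of the functionals $\langle\xi_n\,\cdot\,,\xi_n\rangle$ converge weakly to $a_\xi\le1$. After taking convex combinations, they converge in norm. Set $c_n=\max(a_n,1)^{-1/2}$. Then $\xi_nc_n$ is subtracial and
$$\|\xi_n-\xi_nc_n\|^2\le\tau((a_n-1)_+)\le\|a_n-a_\xi\|_1\to0.$$
So, after halving $\delta$, we may assume that $\xi\in\rL^2(\cS)\otimes\ell^2$.

Choose a unit vector $\zeta$ with $\frac1k\sum_i\langle w_i\xi u_i,\zeta\rangle\ge\delta$, and regard $\xi,\zeta$ as columns. By polar decomposition, $\langle w_i\xi u_i,\zeta\rangle=\Tr(|\zeta|y_i|\xi|u_i)$ for some contractions $y_i\in\cS$. Hence
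$$|\langle w_i\xi u_i,\zeta\rangle|^2\le\big\||\zeta|^{1/2}y_i|\xi|^{1/2}\big\|_2^2\,\big\||\xi|^{1/2}u_i|\zeta|^{1/2}\big\|_2^2\le\langle u_i^*|\xi|u_i,|\zeta|\rangle.$$
Therefore the positive subtracial vector $|\xi|$ satisfies $\|\frac1k\sum_iu_i^*|\xi|u_i\|\ge\delta^2$.

Now let $E\subset\cU(Q)$ be finite and symmetric. Consider the positive contraction $\cP=\frac12+\frac1{2|E|}\sum_{u\in E}\Ad(u)$ of $\rL^2(\cS)$. Each power $\cP^n$ is an average of the above form. So there is a positive subtracial $\zeta_n$ such that $\eta_n=\cP^n\zeta_n$ has norm at least $\delta^2$. The vector $\eta_n$ is positive and subtracial, and $\|(1-\cP)\eta_n\|\le1/n$. Thus $\|[u,\eta_n]\|\to0$ for all $u\in E$.
\end{proof}

For a unitary representation $\pi$ of $\Gamma$, let $\cE(\pi)=\rL^2(\cM)\otimes H_\pi$. Here $du_g$ acts on the left by $du_g\otimes\pi(g)$, and $\cM$ acts on the right on the first factor. If $\pi\wk\pi'$, then $\cE(\pi)\wk\cE(\pi')$.

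For a $\Gamma$-set $V$, let $\cS_V=(\ell^\infty(V)\ovt D)\rtimes\Gamma$, and let $e_v$ be the minimal projections of $\ell^\infty(V)$. We normalize the trace by $\Tr(e_v)=1$. Every vector of $\rL^2(\cS_V)$ is uniquely a sum $\sum_ve_v\xi_v$ with $\xi_v\in\rL^2(\cM)$, and this identifies $\rL^2(\cS_V)$ with $\cE(\ell^2(V))$. We write $Q\lessdot V$ for $Q\lessdot\cS_V$.

We have $\cS_{\Gamma/\Sigma}=\langle\cM,e_{D\rtimes\Sigma}\rangle$. The notation $Q\lessdot\Gamma$ always refers to the action by translation, for which $\rL^2(\cS_\Gamma)=\rL^2(\cM)\otimes_D\rL^2(\cM)$.

\begin{facts}\label{facts-ld}
Let $Q\subset\cM$.
\begin{itemize}
\item[(i)] The relation $Q\lessdot\cS$ persists when $Q$ or $\cS$ is made smaller. If $1\otimes Q\lessdot V$ in $N\ovt\cM$, then $Q\lessdot V$ in $\cM$.
\item[(ii)] If $Q\lessdot V\sqcup V'$, then $Q\lessdot V$ or $Q\lessdot V'$.
\item[(iii)] Let $\cF\wk\rL^2(\cS)$. If $\cF$ has a nonzero $Q$-central vector, or an almost $Q$-central net of subtracial vectors with norms bounded below, then $Q\lessdot\cS$.
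\item[(iv)] If $Q\lessdot V$ and all stabilizers of $V$ are finite, then $Q\lessdot\Gamma$.
\item[(v)] If $D$ is amenable, $Q$ is a factor and $Q\lessdot\Gamma$, then $Q$ is amenable.
\end{itemize}
\end{facts}

\begin{proof}
For (i) and (ii), restrict the functionals. For (iii), use Lemma \ref{lem-crit} with $w_i=u_i^*$. A central vector can first be cut by a spectral projection of its $\rL^1$-density, which commutes with $Q$, and then rescaled. For (iv), note that $\ell^2(V)$ is contained in a multiple of $\ell^2(\Gamma)$. For (v), a limit of the $\varphi_i$ yields a conditional expectation of the injective algebra $\cS_\Gamma$ onto $Q$.
\end{proof}

Let $\xi=\sum_ve_v\xi_v\in\rL^2(\cS_V)$ and $\eta\in\rL^2(\cS_{V'})$ be positive and subtracial. Their fusion is the subtracial vector
$$\xi*\eta=\sum_v\delta_v\otimes\xi_v\eta\in\ell^2(V)\otimes\rL^2(\cS_{V'})=\rL^2(\cS_{V\times V'}).$$
Since $a_\xi=\sum_v\xi_v^*\xi_v$ and $[u,\xi*\eta]=[u,\xi]*\eta+\xi*[u,\eta]$, we have
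\begin{equation}\label{eq-fusion}
\|\xi*\eta\|^2=\tau(a_\xi a_\eta),\qquad\|[u,\xi*\eta]\|\le\|[u,\xi]\|+\|[u,\eta]\|.
\end{equation}

\begin{lem}\label{lem-factor}
Let $M=B\rtimes\Gamma=P_1\ovt P_2$ with type ${\rm II_1}$ factors $P_j$, and assume that $P_1\lessdot V$.
\begin{itemize}
\item[(i)] If $Q\preceq_MP_1$, then $Q\lessdot V$.
\item[(ii)] If $Q\subset N\ovt P_1$ and $Q\lessdot V'$ in $N\ovt M$, then $Q\lessdot V'\times V$.
\end{itemize}
\end{lem}

\begin{proof}
Let $(\eta_l)$ be a witness for $P_1\lessdot V$, with limit density $b\in P_1'\cap M=P_2$.

(i) An ultralimit of $(\eta_l)$ is a nonzero $P_1$-central vector in a normal bimodule weakly contained in $\rL^2(\cS_V)$. So $\cH_1\wk\rL^2(\cS_V)$ by Facts \ref{facts-int}(v), and Facts \ref{facts-ld}(iii) applies.

(ii) Let $(\xi_i)$ be a witness for $Q\lessdot V'$, with limit density $a$. The closed convex hull of $\{ubu^*\mid u\in\cU(P_2)\}$ contains $\tau(b)1$. So $\tau(a(1\otimes ubu^*))>0$ for some $u\in\cU(P_2)$. Apply \eqref{eq-fusion} and Facts \ref{facts-ld}(iii) to the net $\xi_i*(1\otimes u\eta_lu^*)$.
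\end{proof}

\subsection{Algebraic groups}\label{sub-alg}

We work in the following setting.
\begin{itemize}
\item[$(\star)$] We are given a homomorphism $\Gamma\to\bG$ with finite kernel $Z$ and Zariski dense image, where $\bG$ is a linear algebraic group over an algebraically closed field. The identity component $\bG^0=\prod_{i\in I}\bG_i$ is a nonempty product of simple adjoint groups, and its centralizer in $\bG$ is trivial. The preimage $\Gamma^0$ of $\bG^0$ has nonamenable image in each $\bG_i$.
\end{itemize}
The groups of Theorem \ref{C} satisfy $(\star)$ with $\bG$ simple.

A nontrivial $\Gamma\in\mathfrak D$ with trivial amenable radical satisfies $(\star)$ with $Z=\{e\}$. Indeed, $\Gamma$ is linear, since the fields $k_j$ embed into a common field. Take the adjoint semisimple quotient of the identity component of its Zariski closure, and let $\bG^0$ be the product of those simple factors in which the image is nonamenable. Then $\Gamma$ acts on $\bG^0$ by conjugation. The kernel of this action is amenable, hence trivial. Let $\bG$ be the Zariski closure of $\Gamma$ in $\operatorname{Aut}(\bG^0)$.

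Note also that every normal subgroup of such a $\Gamma$ belongs to $\mathfrak D$ and has trivial amenable radical. In particular it is icc or trivial, because FC-centers are amenable.

For $S\subset I$, set $\bG_S=\prod_{i\in S}\bG_i$. These are exactly the connected normal algebraic subgroups of $\bG^0$. For a point $v$ of a $\Gamma$-set, denote by $\bH_v$ the identity component of the Zariski closure of the image of its stabilizer $\Gamma_v$. Then $\bH_{(v,v')}\subset\bH_v\cap\bH_{v'}$, and $\bH_v$ is trivial if and only if $\Gamma_v$ is finite.

\subsection{Singular values}\label{sub-sing}

Let $G=\prod_j\GL_{n_j}(k_j)$, with its standard maximal compact subgroup $K$. For every $g\in G$, fix a Cartan decomposition $g=k_ga_gk'_g$. Here $k_g,k_g'\in K$, and $a_g$ is diagonal with entries of nonincreasing absolute value in each factor. For fixed $s,t\in G$, the element $a_{sgt}a_g^{-1}$ stays in a compact set as $g$ varies.

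Let $\Delta$ be the set of the $\sum_j(n_j-1)$ simple roots. For $\alpha\in\Delta$, denote by $\alpha(g)\ge1$ the ratio of the absolute values of the corresponding consecutive entries of $a_g$. Given $\Theta\subset\Delta$, set
\begin{align*}
G(\Theta,T)&=\{g\mid\alpha(g)\ge T\text{ for all }\alpha\in\Theta\},\\
G_T&=\{g\mid\alpha(g)\le T\text{ for all }\alpha\notin\Theta\}.
\end{align*}
A limit as $g\to_\Theta\infty$ means a limit that is uniform over $g\in G(\Theta,T')$ as $T'\to\infty$. Let $\lambda$ be the left regular representation of $G$.

\begin{lem}\label{lem-geo}
Fix $\Theta\subset\Delta$ and $T_0\geq 1$. There is $c>0$ with the following property. For all $T\geq 1$, $\varepsilon>0$ and finite $E\subset G$, there are maps $f_0,f_1$ from $G$ to the unit sphere of $\rL^2(G)$ such that:
\begin{itemize}
\item[(i)] $\langle f_1(g),f_0(g)\rangle$ is nonnegative on $G$ and at least $c$ on $G_{T_0}$;
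\item[(ii)] $f_0$ has relatively compact range, and $\|f_0(gt)-f_0(g)\|\to0$ as $g\to_\Theta\infty$, for every $t\in G$;
\item[(iii)] $\limsup\|f_1(sg)-\lambda(s)f_1(g)\|\le\varepsilon$ as $g\to_\Theta\infty$ inside $G_T$, for every $s\in E$.
\end{itemize}
\end{lem}

\begin{proof}
Cut matrices into blocks at the positions in $\Theta$. Let $\Pi$ be the block upper triangular subgroup and $J$ the block diagonal subgroup. Let $R\lhd\Pi$ be the solvable subgroup of elements whose diagonal blocks are scalar. Set $H=(K\cap J)R$, a closed subgroup that contains $K\cap\Pi$.

Write $a_g=b_gc_g$, where $c_g$ is scalar on each block and has there the same first entry as $a_g$. For $g\in G_T$, the element $b_g$ stays in a compact subset of $J$. We make two observations, arguing in each factor of $G$ separately.

Firstly, $k_{gt}^{-1}k_g$ accumulates only in $K\cap\Pi$ as $g\to_\Theta\infty$. Indeed, $a_{gt}^{-1}(k_{gt}^{-1}k_g)a_g=k'_{gt}t^{-1}(k'_g)^{-1}$ is bounded. On the left side, the entries of $k_{gt}^{-1}k_g$ below the diagonal blocks are multiplied by scalars that tend to infinity. So these entries tend to $0$.

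Secondly, for $g\in G_T$, the element $x_g=(k_{sg}b_{sg})^{-1}sk_gb_g$ stays in a compact set, and it accumulates only in $H$ as $g\to_\Theta\infty$. Indeed, $y_g=c_{sg}^{-1}x_gc_g$ equals $k'_{sg}(k'_g)^{-1}$, so it lies in $K$. Moreover, $c_{sg}^{-1}c_g$ stays in a compact set. Pass to a subsequence along which $x_g\to x$, $y_g\to y$ and $c_{sg}^{-1}c_g$ converges. Comparing blocks as before shows that $x$ is block upper triangular, that $y$ is block lower triangular, and that their diagonal blocks agree up to scalars. The block diagonal part of $y$ lies in $K\cap J$. Hence $x\in H$.

Let $C\subset H$ be a compact set that contains $K\cap\Pi$ and all these accumulation points for $s\in E$. Let $C_0\subset J$ be a compact set that contains $e$ and all $b_g$ with $g\in G_{T_0}$. Choose a relatively compact open neighborhood $O$ of the identity in the group $\Pi/R$. Let $\Omega\in\rL^2(\Pi/R)$ be the normalized indicator function of $(K\cap J)C_0O$. Then $\Omega$ is $H$-invariant, and $\langle b\Omega,\Omega\rangle\ge2c$ for all $b\in C_0$, where $c>0$ depends only on $\Theta$ and $T_0$.

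Since $R$ is amenable, $\rL^2(\Pi/R)$ is weakly contained in $\rL^2(\Pi)$, and hence in $\lambda|_\Pi$ (see \cite[Appendices F and G]{BHV08}). Approximate the coefficient of $\Omega$ on $C\cup C_0$ by that of a unit vector in $\rL^2(G;\ell^2)$. Average this vector over $K\cap\Pi$, normalize it, and take its pointwise norm. We obtain a $(K\cap\Pi)$-invariant unit vector $F\in\rL^2(G)_+$ such that
$$\|\lambda(x)F-F\|\le\varepsilon\quad(x\in C),\qquad\langle\lambda(b)F,F\rangle\ge c\quad(b\in C_0).$$

Set $f_0(g)=\lambda(k_g)F$ and $f_1(g)=\lambda(k_gb_g)F$. Then (i) holds because $\langle f_1(g),f_0(g)\rangle=\langle\lambda(b_g)F,F\rangle$. Items (ii) and (iii) follow from the two observations.
\end{proof}

\section{Proofs of the main results}

\subsection{Zimmer's method for von Neumann subalgebras}

Assume $(\star)$, and let $Q\subset\cM=D\rtimes\Gamma$. A {\em family} is a collection $\mathfrak H$ of connected algebraic subgroups of $\bG^0$ that is stable under conjugation by $\Gamma$ and under passing to connected algebraic subgroups. We write $Q\lessdot\mathfrak H$ if $Q\lessdot V$ for some $\Gamma$-set $V$ with $\bH_v\in\mathfrak H$ for all $v$.

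In that case, let $d$ be the least integer for which we can moreover achieve $\dim\bH_v\le d$ for all $v$. We say that $V$ is {\em minimal} for $(Q,\mathfrak H)$ if $Q\lessdot V$ and every $\bH_v$ belongs to $\mathfrak H$ and has dimension exactly $d$. By Facts \ref{facts-ld}(ii), minimal sets exist. For the same reason, whenever a minimal set is split into finitely many invariant pieces, one of the pieces is minimal.

\begin{prop}\label{prop-minimal}
Let $V$ be minimal for $(Q,\mathfrak H)$, and let $W=\{\bH_v\mid v\in V\}$ with the conjugation action. Let $\cG\subset\cU(\cM)$ be a group that normalizes $Q$.

Then there is a nonzero $h\in\rL^2(\cS_W)_+$ that commutes with $\cG$ and satisfies $\Tr(h)\le\|h\|_2$ and $\Tr(h\,\cdot\,)|_\cM\le\tau$. In particular, $\cG''\lessdot W$.
\end{prop}

\begin{proof}
The map $v\mapsto\bH_v$ gives an inclusion $\cS_W\subset\cS_V$. For a positive subtracial $\xi\in\rL^2(\cS_V)$, let $h_\xi\in\rL^1(\cS_W)_+$ be the density of $\langle\,\cdot\,\xi,\xi\rangle|_{\cS_W}$. We have $\xi^2=\xi^*\xi=\sum_v\xi_v^*e_v\xi_v$. Moreover, $\Tr_V(e_vy)=\Tr_W(e_{\bH_v}y)$ for $y\in\cS_W$. Therefore $h_\xi=\sum_v\xi_v^*e_{\bH_v}\xi_v$.

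Split $V\times V$ into the set $V_=$ of pairs with $\bH_v=\bH_{v'}$ and its complement $V_{\ne}$. For a second positive subtracial vector $\eta$, we get
$$\|1_{V_=}(\xi*\eta)\|^2=\sum_v\|e_{\bH_v}\xi_v\eta\|^2=\Tr(h_\xi h_\eta).$$
In particular, $h_\xi\in\rL^2(\cS_W)$. Combined with \eqref{eq-fusion}, this gives
\begin{equation}\label{eq-diag}
\tau(a_\xi a_\eta)-\Tr(h_\xi h_\eta)=\|1_{V_{\ne}}(\xi*\eta)\|^2.
\end{equation}

Two distinct connected groups of dimension $d$ meet in dimension less than $d$. So $Q\nld V_{\ne}$ by minimality. Let $(\xi_i)$ be a witness for $Q\lessdot V$, and write $h_i=h_{\xi_i}$ and $a_i=a_{\xi_i}$, with $a_i\to a\ne0$. For $u,u'\in\cG$, the nets $u\xi_iu^*$ and $u'\xi_ju'^*$ are again witnesses. By \eqref{eq-fusion} and Facts \ref{facts-ld}(iii), the part of their fusion over $V_{\ne}$ tends to $0$. So \eqref{eq-diag} gives
$$\lim_{i,j}\langle uh_iu^*,u'h_ju'^*\rangle=\langle uau^*,u'au'^*\rangle.$$

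Taking $u=u'=1$, we see that $(h_i)$ is a Cauchy net in $\rL^2(\cS_W)$. Let $h_\infty$ be its limit. For every convex combination $\cP$ of the maps $\Ad(u)$ with $u\in\cG$, we obtain $\|\cP h_\infty\|_2=\|\cP a\|_2\ge\tau(a)$.

Let $h$ be the element of least norm in the closed convex hull of the $\cG$-orbit of $h_\infty$. It commutes with $\cG$, and $\|h\|_2\ge\tau(a)>0$. The trace is lower semicontinuous on $\rL^2(\cS_W)_+$. Hence $\Tr(h)\le\tau(a)$, and $\Tr(x^*hx)\le\|x\|_2^2$ for all $x\in\cM$.
\end{proof}

We say that $Q\subset\cM$ is {\em Zariski dense} if $Q\nld V$ whenever $\bH_v\ne\bG^0$ for all $v\in V$.

\begin{cor}\label{cor-hull}
Assume $(\star)$.
\begin{itemize}
\item[(i)] If $\bH_v\ne\bG^0$ for all $v\in V$, then $V$ has no $\Gamma$-invariant mean. In particular, $\cM$ is Zariski dense.
\item[(ii)] Let $Q\subset\cM$ be normalized by a group $\cG\subset\cU(\cM)$ such that $\cG''$ is Zariski dense. If $Q\lessdot\mathfrak H$, then $Q\lessdot V$ for some $V$ such that every $\bH_v$ belongs to $\mathfrak H$ and is normal in $\bG^0$.
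\end{itemize}
\end{cor}

\begin{proof}
We start with (ii). Choose a minimal $V$ in which either all the groups $\bH_v$ are normal in $\bG^0$ or none of them is. In the second case, no point of $W$ has a stabilizer whose Zariski closure contains $\bG^0$. Then $\cG''\lessdot W$ contradicts Zariski density.

(i) Take $D=\C$. An invariant mean on $V$ gives almost invariant probability measures in $\ell^1(V)\subset\rL^1(\cS_V)$, so $\rL(\Gamma)\lessdot V$. Replace $V$ by a minimal set for the family of proper subgroups of $\bG^0$, again with all or none of the $\bH_v$ normal. The new set still has an invariant mean.

Proposition \ref{prop-minimal} with $\cG=\Gamma$ gives a nonzero finite invariant measure $w\mapsto\Tr(he_w)$ on $W$. So some $\bH_v$ has finitely many conjugates under $\Gamma$, and is therefore normal in $\bG^0$. Thus all the $\bH_v$ are normal.

For some $i\in I$, the $\Gamma^0$-set $V_i=\{v\mid\bG_i\not\subset\bH_v\}$ has positive mass. Its stabilizers have finite image in $\bG_i$. So the image of $\Gamma^0$ in $\bG_i$ acts with finite stabilizers and an invariant mean on the quotient of $V_i$ by $\ker(\Gamma^0\to\bG_i)$. This image is then amenable, contrary to $(\star)$.

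Finally, $\cM\lessdot V$ would give an invariant mean by restriction to $\ell^\infty(V)$.
\end{proof}

\subsection{Commuting subalgebras}

This subsection does not use $(\star)$.

\begin{thm}\label{thm-bound}
Let $\Gamma<G=\prod_j\GL_{n_j}(k_j)$ be discrete, and set $r=\sum_j(n_j-1)$. If $Q_0,\dots,Q_r$ are pairwise commuting subalgebras of $\cM=D\rtimes\Gamma$, then $Q_n\lessdot\Gamma$ for some $n$.
\end{thm}

\begin{proof}
A function $f\in\ell^\infty(\Gamma)$ acts on $\rL^2(\cM)$ by $du_g\mapsto f(g)du_g$. We say that a group $\cG\subset\cU(\cM)$ {\em reaches} a set $\Theta\subset\Delta$ if
$$\inf_T\,\sup_{y\in\cG}\|1_{G(\Theta,T)}y\|_2>0.$$
The trivial group reaches $\emptyset$, and $|\Delta|=r$. So the theorem follows by applying the next claim $r+1$ times.

\begin{claim}
Assume that $\cG$ reaches $\Theta$ and commutes with a subalgebra $Q$ such that $Q\nld\Gamma$. Then $\cG\,\cU(Q)$ reaches a set that strictly contains $\Theta$.
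\end{claim}

Suppose that it does not. Choose $\delta>0$ and $x_n\in\cG$ with $\|1_{G(\Theta,n)}x_n\|_2\ge\delta$. Fix a free ultrafilter $\omega$ and set $x=(x_n)\in\cM^\omega$. Let $\mathbb H\supset\rL^2(\cM^\omega)$ be the Hilbert space ultrapower of $\rL^2(\cM)$, and let $\cM_0$ be the linear span of the elements $du_g$.

On $\mathbb H$, consider the projections $e=\bigwedge_T1_{G(\Theta,T)}$ and $p_T=1_{G_T}$. Translations change singular values by bounded factors, so $e$ commutes with the left and right actions of $\cM_0$. We have $\|ex\|\ge\delta$. For $u\in\cU(Q)$ and a contraction $w\in\cM_0$,
$$\|ex\|\le\|w^*e(ux)\|+\|w-u\|_2.$$
So $\|e(ux)\|\ge\delta$ by Kaplansky's density theorem.

Next, $(1-p_T)e\le\sum_{\alpha\notin\Theta}1_{G(\Theta\cup\{\alpha\},T)}$. Our supposition therefore gives
\begin{equation}\label{eq-tight}
\lim_{T\to\infty}\,\sup_{u\in\cU(Q)}\|(1-p_T)e(ux)\|=0.
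\end{equation}
Fix $T_0$ such that $\|p_{T_0}e(ux)\|\ge\delta/2$ for all $u\in\cU(Q)$. Let $c$ be given by Lemma \ref{lem-geo}, and set $\varepsilon=c\delta^2/16$.

Since $Q\nld\Gamma$, Lemma \ref{lem-crit} provides $u_1,\dots,u_k\in\cU(Q)$ such that
\begin{equation}\label{eq-gap}
\Big\|\frac1k\sum_iw_i^*\xi u_i\Big\|<\varepsilon
\end{equation}
for all $\cF\wk\rL^2(\cS_\Gamma)$, all subtracial $\xi\in\cF$ and all contractions $w_i\in\cM$. Choose contractions $w_i\in\cM_0$ with $\|w_i-u_i\|_2\le\varepsilon$. Then choose $T$ with $\|(1-p_T)ex\|\le\varepsilon$.

Let $\mathbb H'\supset\mathbb H\otimes\rL^2(G)$ be the ultrapower of $\cE(\lambda|_\Gamma)$. Maps $f_0,f_1$ as in Lemma \ref{lem-geo} define isometries $U_0,U_1:\mathbb H\to\mathbb H'$ by $U_l(du_g)=du_g\otimes f_l(g)$. Only finitely many group elements occur in $w_1,\dots,w_k$. So by Lemma \ref{lem-geo}(iii), we can choose $f_0,f_1$ such that $\|(w_iU_1-U_1w_i)p_Te\|\le\varepsilon$ for all $i$. Then
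$$\|U_1e(u_ix)-w_iU_1p_Tex\|\le3\varepsilon.$$
Since $u_ix=xu_i$, Lemma \ref{lem-geo}(i) gives
$$\langle U_1e(u_ix),U_0e(xu_i)\rangle\ge c\|p_{T_0}e(u_ix)\|^2\ge4\varepsilon.$$
Combining the last two estimates and averaging over $i$, we obtain
\begin{equation}\label{eq-big}
\Big\|\frac1k\sum_iw_i^*U_0e(xu_i)\Big\|\ge\varepsilon.
\end{equation}

It remains to realize these vectors in a bimodule to which \eqref{eq-gap} applies. Let $\mathscr A$ be the space of all $f\in\ell^\infty(\Gamma)$ such that $f(gt)-f(g)\to0$ as $g\to_\Theta\infty$, for every $t\in\Gamma$. It is invariant under left translations. For $f\in\mathscr A$, the operator $fe$ commutes with the left action of $D$ and the right action of $\cM_0$.

Let $\cK\subset\mathbb H$ be the closed linear span of the spaces $fe\rL^2(\cM^\omega)$ with $f\in\mathscr A$. It is invariant under both actions of $\cM_0$. As a $D$-$\cM_0$-bimodule, it is spanned by the ranges of bounded intertwiners from $\rL^2(\cM^\omega)$, so it embeds into a multiple of $\rL^2(\cM^\omega)$. Hence its right $\cM_0$-action extends to a normal action of $\cM$, and $\cK\wk\rL^2(\cM)$ as $D$-$\cM$-bimodules. We always use this normal extension, which need not agree with the action of $\cM$ on the ultrapower.

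Set $\cF=\cK\otimes\rL^2(G)\subset\mathbb H'$. Since $\Gamma$ is discrete, $\lambda|_\Gamma$ is a multiple of the regular representation of $\Gamma$. The unitary $u_g\otimes\zeta\mapsto u_g\zeta\otimes\delta_g$ identifies $\rL^2(\cM)\otimes_D\cK$ with $\cK\otimes\ell^2(\Gamma)$ as $\cM_0$-bimodules. Thus $\cF$ is a normal $\cM$-bimodule, and
$$\cF\wk\rL^2(\cM)\otimes_D\rL^2(\cM)=\rL^2(\cS_\Gamma).$$

Expand $f_0$ in an orthonormal basis of $\rL^2(G)$. By Lemma \ref{lem-geo}(ii), the expansion converges uniformly and its coordinates lie in $\mathscr A$. So $U_0e$ is a right $\cM_0$-linear contraction from $\rL^2(\cM^\omega)$ into $\cF$. By normality, it is right $\cM$-linear. Consequently, $\xi=U_0ex$ is subtracial and $U_0e(xu_i)=\xi u_i$. Now \eqref{eq-big} contradicts \eqref{eq-gap}.
\end{proof}

\subsection{Iterating a tensor product decomposition}\label{sub-iter}

Assume $(\star)$. Let $B=\rL^\infty(X)$ for a pmp action of $\Gamma$, possibly on one point. Assume that $M=B\rtimes\Gamma=P_1\ovt P_2$ with type ${\rm II_1}$ factors $P_j$. Define trace preserving embeddings
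\begin{align*}
\kappa&:M\to M\ovt M,&\kappa(x_1x_2)&=x_1\otimes x_2&&(x_j\in P_j),\\
\theta&:M\to M\ovt M\ovt M,&\theta(bu_g)&=bu_g\otimes\kappa(u_g)&&(b\in B,\ g\in\Gamma).
\end{align*}
We always regard an algebra $N\ovt M$ as the crossed product $(N\ovt B)\rtimes\Gamma$ determined by its {\em last} leg.

\begin{lem}\label{lem-far}
Let $\Sigma_1,\dots,\Sigma_m$ be subgroups of $\Gamma$ that are permuted by conjugation and satisfy $P_2\npreceq_MB\rtimes\Sigma_l$ for all $l$. Let $\Gamma$ act on $V=\Gamma\setminus\bigcup_l\Sigma_l$ by conjugation.
\begin{itemize}
\item[(i)] If $P_2$ is amenable, then $V$ has an invariant mean.
\item[(ii)] If $Q\subset N\ovt M$ and $(\id\otimes\theta)(Q)\lessdot\Gamma$, then $Q\lessdot V$.
\end{itemize}
\end{lem}

\begin{proof}
For an $M$-bimodule $\cH$, let $\pi_\cH$ be the representation $\eta\mapsto u_g\eta u_g^*$ of $\Gamma$. Let $\pi$ be the restriction of $\pi_{\rL^2(M)}$ to $\rL^2(B)\otimes\ell^2(V)$.

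Take $y=(y_n)\in P_2^\omega$ as in Facts \ref{facts-int}(i) for the subalgebras $B\rtimes\Sigma_l$. Since $y$ commutes with $P_1$, Facts \ref{facts-int}(v) gives $\cH_1\wk\overline{MyM}\subset\rL^2(M^\omega)$. Every vector in the linear span of $MyM$ is represented by a sequence in $\rL^2(B)\otimes\ell^2(V)$. Hence $\pi_{\cH_1}\wk\pi$.

(i) If $P_2$ is amenable, then $\rL^2(M)\wk\cH_1$. So $\pi$ has almost invariant vectors, and these give an invariant mean on $V$.

(ii) Write $\cM=N\ovt M=D\rtimes\Gamma$. The $\rL^2$-space of the algebra $\cS_\Gamma$ associated with $\cM\ovt M\ovt M$ is $\rL^2(\cM)\otimes\cH$, where $\cH=\rL^2(M)\otimes\rL^2\langle M,e_B\rangle$. Regard $\cH$ as an $M$-bimodule through $\kappa$. As a $P_1$-bimodule, $\rL^2(M)$ is a multiple of $\rL^2(P_1)$. Since $B$ is amenable, $\rL^2\langle M,e_B\rangle$ is weakly contained in the coarse $P_2$-bimodule. Thus $\cH\wk\cH_1$, and $\pi_\cH\wk\pi$.

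Regard $\rL^2(\cM)\otimes\cH$ as an $\cM$-bimodule through $\id\otimes\theta$. The unitary $du_g\otimes\eta\mapsto du_g\otimes\eta u_g^*$ identifies it with $\cE(\pi_\cH)$. Moreover,
$$\cE(\pi_\cH)\wk\cE(\pi)=\rL^2(\cS),\quad\text{where}\quad\cS=(\ell^\infty(V)\ovt B\ovt D)\rtimes\Gamma.$$
A witness for $(\id\otimes\theta)(Q)\lessdot\Gamma$ is subtracial for $\cM$ and almost central for $Q$. So $Q\lessdot\cS$ by Facts \ref{facts-ld}(iii). Since $\cS_V\subset\cS$, we get $Q\lessdot V$.
\end{proof}

\begin{lem}\label{lem-nonam}
The factors $P_1$ and $P_2$ are nonamenable. Hence $P_j\nld\Gamma$ for $j=1,2$.
\end{lem}

\begin{proof}
As $B\rtimes Z$ is of type I, we have $P_2\npreceq_MB\rtimes Z$. The centralizer of $\bG^0$ is trivial, so $\bH_v\ne\bG^0$ for every point $v$ of the conjugation $\Gamma$-set $\Gamma\setminus Z$. By Corollary \ref{cor-hull}(i) and Lemma \ref{lem-far}(i), $P_2$ is nonamenable. By symmetry, so is $P_1$. The last assertion follows from Facts \ref{facts-ld}(v).
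\end{proof}

Let $M_n=M^{\ovt(2n+1)}$, and embed $M_n$ into $M_{n+1}$ as $1\otimes1\otimes M_n$. Define $\theta_n:M\to M_n$ by $\theta_0=\id$ and
$$\theta_{n+1}=(\id\otimes\theta)\circ\theta_n=(\id\otimes\theta_n)\circ\theta.$$
In both expressions the outer map acts on the last leg. They agree by induction.

Set $Q_n=\theta_n(P_1)$. Since $\theta(M)\subset M\ovt M\ovt P_2$, we have
\begin{equation}\label{eq-nest}
\theta_{n'}(M)\subset M^{\ovt2(n'-n)}\ovt\theta_n(P_2)\quad\text{whenever }n'>n.
\end{equation}
So the algebras $Q_n$ commute pairwise. Theorem \ref{thm-bound}, applied in $M_r$, and Facts \ref{facts-ld}(i) now give
\begin{equation}\label{eq-stop}
\text{if }\Gamma\in\mathfrak D,\text{ then }Q_n\lessdot\Gamma\text{ in }M_n\text{ for some }n\ge0.
\end{equation}

\subsection{Proof of Theorem \ref{C}}

Assume that $M=\rL^\infty(X)\rtimes\Gamma=P_1\ovt P_2$ with type ${\rm II_1}$ factors $P_j$, and keep the above notation. Since $\bG$ is simple, Corollary \ref{cor-hull}(ii) and Facts \ref{facts-ld}(iv) give the following principle. If $Q\nld\Gamma$ and $Q$ is normalized by a group that generates a Zariski dense subalgebra, then $Q$ is Zariski dense.

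The algebra $Q_0=P_1$ is normalized by $\cU(P_1)\cU(P_2)$, which generates $M$. So $Q_0$ is Zariski dense by Lemma \ref{lem-nonam} and Corollary \ref{cor-hull}(i). It remains Zariski dense in every $M_n$, by Facts \ref{facts-ld}(i).

Assume that $Q_n$ is Zariski dense. Then $Q_n\nld\Gamma\setminus Z$, so $Q_{n+1}\nld\Gamma$ by Lemma \ref{lem-far}(ii). As $Q_{n+1}$ commutes with $Q_0$, the principle shows that $Q_{n+1}$ is Zariski dense. By induction, $Q_n\nld\Gamma$ for all $n$. This contradicts \eqref{eq-stop}. \qed

\subsection{Proof of Theorem \ref{A}}

We use Subsection \ref{sub-iter} with $B=\C$, $Z=\{e\}$ and $M=\rL(\Gamma)$. For $S\subset I$, let $C_S$ be the centralizer of $\bG_S$ in $\Gamma$.

\begin{claim}\label{claim-hull}
For $j=1,2$, there are a nonempty $\Gamma$-invariant set $S_j\subset I$ and a $\Gamma$-set $V_j$ such that:
\begin{itemize}
\item[(a)] $P_j\lessdot V_j$, and $\bH_v=\bG_{S_j}$ for all $v\in V_j$;
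\item[(b)] whenever $P_j\lessdot V'$, we have $\bG_{S_j}\subset\bH_{v'}$ for some $v'\in V'$.
\end{itemize}
\end{claim}

Take $V_j$ minimal for $P_j$ and the family of all connected subgroups of $\bG^0$. We may assume that either all or none of the groups $\bH_v$ are normalized by $\Gamma$. Proposition \ref{prop-minimal}, with $\cG=\cU(P_1)\cU(P_2)$, gives an element $h$ that commutes with $M$.

The coefficients of $h$ in the orthonormal basis $(e_wu_g)$ are square summable and invariant under $(w,g)\mapsto(sw,sgs^{-1})$. Since $\Gamma$ is icc, it follows that $h=\sum_wc_we_w$ with $c_w\ge0$. The inequality $\sum_wc_w\le(\sum_wc_w^2)^{1/2}$ forces exactly one $c_w$ to be nonzero. The corresponding $w$ is fixed by $\Gamma$.

So every $\bH_v$ is of the form $\bG_S$ with $S$ invariant. Splitting $V_j$ once more, we get (a). The set $S_j$ is nonempty by Lemma \ref{lem-nonam} and Facts \ref{facts-ld}(iv). If $P_j\lessdot V'$, then $P_j\lessdot V'\times V_j$ by Lemma \ref{lem-factor}(ii). Minimality then gives (b).

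\begin{claim}\label{claim-dense}
For every $n\ge0$, the algebra $\widetilde Q_n=\theta_n(M)\vee Q_0\vee\cdots\vee Q_{n-1}$ is Zariski dense in $M_n$.
\end{claim}

For $n=0$, this is Corollary \ref{cor-hull}(i). Let $n\ge1$ and assume that $\widetilde Q_n\lessdot V$. Set $\kappa_n=(\id\otimes\theta_{n-1})\circ\kappa$, so that $\theta_n(u_g)=u_g\otimes\kappa_n(u_g)$. Restrict the functionals to the subalgebra obtained by deleting the first tensor leg. The restrictions are almost invariant under the unitaries $\kappa_n(u_g)$ and under $\cU(Q_l)$ for $l<n$.

Since $B=\C$, the unitaries $\kappa_n(u_g)$ generate $\kappa_n(M)=P_1\ovt\theta_{n-1}(P_2)$. So the restrictions are almost invariant under the unitaries of
$$1\otimes(\theta_{n-1}(P_2)\vee Q_0\vee\cdots\vee Q_{n-1})=1\otimes\widetilde Q_{n-1}.$$
Hence $\widetilde Q_{n-1}\lessdot V$, and the claim follows by induction.

\begin{claim}\label{claim-int}
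We have $P_2\preceq_M\rL(C_{S_1})$.
\end{claim}

Suppose not. For $g\notin C_{S_1}$, the Zariski closure of the centralizer of $g$ does not contain $\bG_{S_1}$. So Claim \ref{claim-hull}(b) gives $P_1\nld\Gamma\setminus C_{S_1}$. By Lemma \ref{lem-far}(ii), we get $Q_1\nld\Gamma$.

Next, $P_2\npreceq_M\rL(C_{\{i\}})$ for every $i\in S_2$. Otherwise $P_2\lessdot\Gamma/C_{\{i\}}$. The stabilizers of this $\Gamma$-set are groups $C_{\{i'\}}$ with $i'\in S_2$, whose Zariski closures do not contain $\bG_{S_2}$. This would contradict Claim \ref{claim-hull}(b).

Thus Lemma \ref{lem-far} applies to $V=\Gamma\setminus\bigcup_{i\in S_2}C_{\{i\}}$. Let $\mathfrak H$ be the family of connected subgroups of $\bG^0$ that contain no $\bG_i$ with $i\in S_2$. Then $\bH_v\in\mathfrak H$ for all $v\in V$.

Let $n\ge1$ and assume that $Q_{n+1}\lessdot\Gamma$. By Lemma \ref{lem-far}(ii), we have $Q_n\lessdot\mathfrak H$. The algebra $Q_n$ is normalized by $\theta_n(\cU(P_1)\cU(P_2))$ and by $\cU(Q_l)$ for $l<n$, and these groups generate $\widetilde Q_n$. So Claim \ref{claim-dense} and Corollary \ref{cor-hull}(ii) give a $\Gamma$-set $V'$ such that $Q_n\lessdot V'$ and $\bH_{v'}\subset\bG_{I\setminus S_2}$ for all $v'\in V'$.

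By \eqref{eq-nest}, we have $Q_n\subset M^{\ovt2n}\ovt P_2$. So Lemma \ref{lem-factor}(ii) yields $Q_n\lessdot V'\times V_2$. The stabilizers of $V'\times V_2$ are finite, and hence $Q_n\lessdot\Gamma$.

We have shown that $Q_{n+1}\lessdot\Gamma$ implies $Q_n\lessdot\Gamma$ for all $n\ge1$. Since $Q_0\nld\Gamma$ and $Q_1\nld\Gamma$, this contradicts \eqref{eq-stop}. Claim \ref{claim-int} is proved.

\medskip

We now recover the decomposition of $\Gamma$. Consider the normal subgroups $\Gamma_2=C_{S_1}$ and $\Sigma=\Gamma\cap\bG_{S_1}$. The first is infinite by Claim \ref{claim-int}. The second is Zariski dense in $\bG_{S_1}$ by Claim \ref{claim-hull}(a). In particular, both are icc. An element of $\Gamma$ whose $\Sigma$-conjugacy class is finite centralizes $\bG_{S_1}$. Hence $\rL(\Sigma)'\cap M=\rL(\Gamma_2)$.

By Claim \ref{claim-int} and Facts \ref{facts-int}(ii), we have $\rL(\Gamma_2)'\cap M\preceq_MP_1$, and so $\rL(\Sigma)\preceq_MP_1$. By Facts \ref{facts-int}(iii), after replacing $(P_1,P_2)$ with a unitary conjugate of $(P_1^t,P_2^{1/t})$, we may assume that $\rL(\Sigma)\subset P_1$. The new $P_1$ embeds into the old one in the sense of Popa. So it still satisfies $P_1\lessdot V_1$, by Lemma \ref{lem-factor}(i).

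Taking commutants gives $P_2\subset\rL(\Gamma_2)$. By Facts \ref{facts-int}(iv), we get $\rL(\Gamma_2)=A\ovt P_2$, where $A=\rL(\Gamma_2)\cap P_1$ is a factor. We have $A\lessdot\Gamma/\Gamma_2$, so Lemma \ref{lem-factor}(ii) gives $A\lessdot(\Gamma/\Gamma_2)\times V_1$. This $\Gamma$-set has finite stabilizers, because $\bG_{S_1}$ has trivial center. Thus $A$ is amenable, by Facts \ref{facts-ld}(iv) and (v).

Lemma \ref{lem-nonam}, applied to the group $\Gamma_2$, shows that $A$ is not of type ${\rm II_1}$. So $A$ is a matrix algebra. Moving it from $P_1$ to $P_2$ is one more amplification, after which $P_2=\rL(\Gamma_2)$.

Finally, let $\Gamma_1$ be the normal subgroup of the elements of $\Gamma$ whose $\Gamma_2$-conjugacy class is finite. Then $P_1=\rL(\Gamma_2)'\cap M\subset\rL(\Gamma_1)$. Since $\Gamma_2$ is icc, $\Gamma_1\cap\Gamma_2=\{e\}$, and so $\Gamma_1$ and $\Gamma_2$ commute. Therefore $P_1=\rL(\Gamma_1)$ and $\Gamma=\Gamma_1\times\Gamma_2$. \qed

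\subsection{Proof of Corollary \ref{B}}

Every nontrivial direct factor of $\Gamma$ is an infinite normal subgroup, so its Zariski closure contains some $\bG_i$. Commuting factors cannot share an index $i$. Hence a direct product decomposition of $\Gamma$ has at most $|I|$ nontrivial factors, and we can write $\Gamma=\Gamma_1\times\cdots\times\Gamma_k$ with nontrivial indecomposable groups $\Gamma_l$. By Theorem \ref{A}, each $\rL(\Gamma_l)$ is prime.

Let $\Gamma=\Lambda_1\times\Lambda_2$ be another decomposition. As $\Gamma$ has trivial center, $\Gamma_l$ is the centralizer of $\prod_{l'\ne l}\Gamma_{l'}$. Centralizers split along direct products, so $\Gamma_l=(\Gamma_l\cap\Lambda_1)\times(\Gamma_l\cap\Lambda_2)$. Thus each $\Gamma_l$ lies in $\Lambda_1$ or in $\Lambda_2$. In other words, every direct factor of $\Gamma$ is a product of some of the $\Gamma_l$. This proves uniqueness.

For the last assertion, Theorem \ref{A} now gives $T_1\subset\{1,\dots,k\}$ and $t>0$ such that
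$$P_1^t\cong\rL\Big(\prod_{l\in T_1}\Gamma_l\Big)\quad\text{and}\quad P_2^{1/t}\ovt P_3\ovt\cdots\ovt P_p\cong\rL\Big(\prod_{l\notin T_1}\Gamma_l\Big).$$
We conclude by induction on $p$. \qed

\end{document}
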